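\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\pR}{{\mathbb{R}_+^{n+1}}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\oN}{{\overline{N}}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[Liouville-Type Theorems with Flat or Singular Infinity]{Liouville-Type Theorems for Manifolds with a Flat or Singular Conformal Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete $(n+1)$-manifold with $Ric\ge -n$ is the hyperbolic space if its conformal infinity contains $\R^n$, $n\ge2$. For $n\ge3$, one may replace $\R^n$ by the complement in $S^n$ of any closed set of finite $\frac{n(n-2)}{n+2}$-dimensional Hausdorff measure. The metric only has to approach a model in $C^0$, locally along the boundary, and the required rate is optimal. We deduce a Liouville-type theorem for compactified metrics under a sharp lower bound on the scalar curvature, and a uniqueness theorem for Einstein fillings of Kleinian manifolds.
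\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and setup}
Let $(X^{n+1},g_+)$, $n\ge2$, be a smooth, connected, complete Riemannian manifold. It is called conformally compact Einstein (CCE) if $Ric_{g_+}=-ng_+$, if $X$ is the interior of a compact manifold with boundary, and if $\tau^2g_+$ extends to a metric on that manifold for a boundary defining function $\tau$. The conformal class induced on the boundary is the conformal infinity.

Given a positive function $\rho$ on $X$, we write $g^*=\rho^2g_+$ and denote its connection and scalar curvature by $\nabla^*$ and $R^*$. Following Case and Chang \cite{CC}, we call $g^*$ adapted with parameter $s=\frac n2+\gamma$, $\gamma>0$, if
\begin{equation}\label{eq:adapted}
\begin{cases}
-\Delta_+\rho^{n-s}-s(n-s)\rho^{n-s}=0 & \text{when } s\ne n,\\
-\Delta_+\log\rho=n & \text{when } s=n.
\end{cases}
\end{equation}

When a sequence of adapted metrics is blown up at the boundary, as in the compactness theory of Chang and Ge \cite{CG1,CG2}, the limit has conformal infinity $\R^n$. One wants to show that it is the flat half-space $\pR=\{z=(x,y): x\in\R^n,\ y>0\}$. S.~Lee \cite{L} proved this when $g_+$ is already known to be the hyperbolic metric $y^{-2}|dz|^2$. He assumed that $|\nabla^*\rho|\le1$, and that $g^*$ either is adapted with $\gamma\le\frac n2+1$ or has $R^*\ge0$.

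Later work allows $g_+$ to be an unknown Einstein metric. Lee and Wang \cite{LW} obtained rigidity for $n\ge3$ under a small quadratic decay bound on the curvature of $g^*$. Chang and Ge obtained it for $n=3$ \cite{CG2} and $n\ge4$ \cite{CG3}, assuming among other things decay of the Ricci curvature of $g^*$ and positive injectivity radii. Recently Loren \cite[Theorem 4.3]{Lo} and Mazurowski, Wang, Yao and Zhou \cite{MWYZ} removed these global conditions for Einstein metrics with $n=3$. According to \cite{MWYZ}, Chang and Ge have also done so in a revision of \cite{CG2}. For the earlier rigidity theorems in which the conformal infinity is the whole sphere, see \cite{Q,ST,DJ,LQS}.

Our aim is to treat every dimension, to replace the Einstein equation by an inequality, and to allow much more than one point of the sphere to be missing. We use the following local notion of conformal infinity.

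\begin{definition}\label{def:infinity}
Let $(M,h)$ be a smooth Riemannian $n$-manifold without boundary, not necessarily compact or connected. We say that $(M,[h])$ \emph{lies at infinity} of $(X,g_+)$ if there are a smooth manifold $\oN$ with boundary $M$, whose interior $N$ is identified with an open subset of $X$, a smooth defining function $\tau$ on $\oN$, and a metric $g_0$ on $N$, such that:

(1) $\tau^2g_0$ extends to a $C^2$ metric on $\oN$, which induces on $M$ a metric conformal to $h$.

(2) As $\tau\to0$, uniformly on compact subsets of $\oN$,
\begin{equation}\label{eq:decay}
|Ric_{g_0}+ng_0|_{g_0}+|g_+-g_0|_{g_0}=o(\tau^2).
\end{equation}
\end{definition}

Taking $g_0=g_+$, we see that the definition covers Einstein metrics with a $C^2$ conformal compactification along $M$. It also covers such compactifiable metrics with $Ric_{g_+}\ge-ng_+$ and $R_{g_+}+n(n+1)=o(\tau^2)$. Taking $g_0$ hyperbolic, we see that $\R^n$ lies at infinity if $g_+=y^{-2}(|dz|^2+o(y^2))$ locally uniformly near $\R^n$, with no condition on derivatives. Nothing is assumed about $X\setminus N$, or about uniformity as one leaves compact subsets of $M$.

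\subsection{Main results}
We write $\cH^d$ for the $d$-dimensional Hausdorff measure and set
\[
d_n=\frac{n(n-2)}{n+2}=n-4+\frac8{n+2}.
\]
The principal result is the following.

\begin{theorem}\label{main:rigidity}
Let $(X^{n+1},g_+)$ be complete and connected, and let $\Lambda\subset S^n$ be closed. Assume:

(1) $Ric_{g_+}\ge-ng_+$.

(2) $S^n\setminus\Lambda$, with its standard conformal structure, lies at infinity.

(3) Either $n\ge3$ and $\cH^{d_n}(\Lambda)<\infty$, or $n=2$ and $\Lambda$ is one point.

Then there is an isometry of $(X,g_+)$ onto $\Hy^{n+1}$ which extends continuously to the identity on $S^n\setminus\Lambda$.
\end{theorem}

The theorem of \cite{Lo,MWYZ} is the case in which $n=3$, $\Lambda$ is a point, and $g_+=g_0$ is Einstein. In higher dimensions, the one-point case removes the curvature and injectivity assumptions of \cite{LW,CG3}. The theorem also applies to the cylinder $\R\times S^{n-1}$, to $\Hy^{k+1}\times S^{n-k-1}$ for $1\le k\le d_n$, and to complements of Cantor sets of dimension less than $d_n$. Even for $\Lambda=\emptyset$ it requires less than \cite{DJ,LQS}, since only the $C^0$ behavior of $g_+$ is prescribed.

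In Section 6 we show that $o(\tau^2)$ cannot be replaced by $O(\tau^2)$, that two points cannot be removed when $n=2$, and that an equator cannot be removed in any dimension. We do not know whether $d_n$ is the optimal dimension for $n\ge3$.

The next theorem extends the Liouville-type theorems of \cite{L} to an unknown background metric, with the best possible scalar curvature condition.

\begin{theorem}\label{main:liouville}
Let $(X^{n+1},g_+)$, $n\ge2$, be complete and connected with $Ric_{g_+}\ge-ng_+$, and suppose that $\R^n$ lies at infinity. Let $\rho\in C^2(X)$ be positive. Assume:

(1) $g^*=\rho^2g_+$ extends to a continuous metric on $\oN$ inducing $|dx|^2$ on $\R^n$.

(2) $|\nabla^*\rho|\le1$.

(3) $\rho^2R^*\ge-c\,(1-|\nabla^*\rho|^2)$ for some constant $c<n$.

Then $(X,g_+,\rho)$ is isometric to $(\pR,y^{-2}|dz|^2,y)$, so that $g^*$ is flat. The same conclusion holds if (3) is replaced by the assumption that $g^*$ is adapted, with any $\gamma>0$.
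\end{theorem}

The condition $R^*\ge0$ of \cite{L} is the case $c=0$. The theorem fails for $c=n$, already on the hyperbolic space.

For $n\ge3$, Theorem \ref{main:rigidity} comes from a volume inequality. Put $q=\frac{2n}{n-2}$ and $L_h=-\frac{4(n-1)}{n-2}\Delta_h+R_h$. The Yamabe constant of a possibly noncompact manifold $(\widehat M,h)$ is
\[
Y(\widehat M)=\inf\Big\{\int\varphi L_h\varphi\,dV_h:\ \varphi\in C_c^\infty(\widehat M),\ \|\varphi\|_{L^q}=1\Big\}.
\]
In particular $Y(S^n)=n(n-1)|S^n|^{2/n}$. Let $V(\ell)$ be the volume of a ball of radius $\ell$ in $\Hy^{n+1}$.

\begin{theorem}\label{main:volume}
Let $(\widehat M^n,h)$, $n\ge3$, be complete and connected with $R_h\ge0$ and $Y(\widehat M)>0$. Let $\Lambda\subset\widehat M$ be a closed set of locally finite $\cH^{d_n}$-measure. Suppose that $(\widehat M\setminus\Lambda,[h])$ lies at infinity of a complete connected manifold $(X^{n+1},g_+)$ with $Ric_{g_+}\ge-ng_+$. Then, for all $p\in X$ and $\ell>0$,
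\[
\frac{\Vol B(p,\ell)}{V(\ell)}\ge\Big(\frac{Y(\widehat M)}{Y(S^n)}\Big)^{n/2}.
\]
\end{theorem}

For conformally compact $X$ with conformal infinity $\widehat M$, this is the inequality of Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}.

Large sets $\Lambda$ arise naturally on universal covers. This gives a uniqueness theorem for CCE metrics with no curvature assumption.

\begin{corollary}\label{main:kleinian}
Let $n\ge3$, and let $\Gamma$ be a torsion-free convex cocompact group of isometries of $\Hy^{n+1}$ whose limit set $\Lambda$ has Hausdorff dimension at most $d_n$. Let $(X,g_+)$ be a CCE manifold of class $C^2$ with conformal infinity $(S^n\setminus\Lambda)/\Gamma$. If $\pi_1(\partial X)\to\pi_1(\overline X)$ is injective, then $(X,g_+)$ is isometric to $\Hy^{n+1}/\Gamma$.
\end{corollary}

The injectivity holds on the manifold $\Hy^{n+1}/\Gamma$ itself, so there the hyperbolic metric is the only CCE metric with this conformal infinity, up to isometry. Since $d_n>\frac{n-2}2$, the range includes conformal infinities of negative Yamabe type (see \cite{N}). For $S^1\times S^{n-1}$, Chang, Yang and Zhang \cite{CYZ} proved that nonpositively curved Einstein fillings are hyperbolic. The AdS--Schwarzschild fillings \cite{HaP} show that the injectivity cannot be dropped.

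The outline of our proof is that of \cite{ST,DJ,LQS}, which was carried to noncompact boundaries in \cite{CG2,Lo,MWYZ}. The distance from a point $p$ induces a metric $h_p$ at infinity, whose volume is bounded above by volume comparison and below by a Sobolev inequality. As in \cite{MWYZ}, we use volumes of balls and the distributional Laplacian comparison, and so avoid the cut locus. Two steps are different here.

First, the argument of \cite{MWYZ} rests on derivative estimates obtained from the geodesic equation, and these are not available under \eqref{eq:decay}. We instead prove that the scalar curvature of $h_p$ is at most $n(n-1)$ in the viscosity sense, by rescaling along a single ray.

Second, we do not test the resulting inequality against a cut-off of the conformal factor. We compare that factor with the solution of a linear equation and remove $\Lambda$ for the difference. This is what produces the exponent $d_n$.

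\subsection{Organization of the paper}
Section 2 collects standard facts and constructs defining functions for the model metric. Section 3 contains the analytic Liouville-type theorems and the lower volume bounds that follow from them. In Section 4 we construct $h_p$ and estimate its volume and scalar curvature. The main results are proved in Section 5, and Section 6 gives the examples.

\section{Preliminaries}

In this section we state the known results that we use and examine the model metric $g_0$.

\subsection{Comparison theorems and maximum principles}
Let $(X^{n+1},g_+)$ be complete with $Ric_{g_+}\ge-ng_+$, and let $t=d(p,\cdot)$. The Laplacian comparison theorem says that
\begin{equation}\label{eq:laplace}
\Delta_+t\le n\coth t
\end{equation}
in distributions on $X\setminus\{p\}$. By the Bishop--Gromov theorem, $\Vol B(p,\ell)/V(\ell)$ is nonincreasing in $\ell$. Its limit $\Theta(p)$ as $\ell\to\infty$ is at most $1$, and $\Theta(p)=1$ only if $X$ is isometric to $\Hy^{n+1}$.

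We use the weak maximum principle in the following form \cite[Theorem 8.16]{GT}. Let $A$ be a bounded, uniformly elliptic matrix field on the Euclidean unit ball $B$, let $F$ be a bounded vector field, and let $f$ be Lipschitz on $\overline B$ with $\dv(A\nabla f)\le\dv F$ weakly. Then
\begin{equation}\label{eq:GT}
\inf_Bf\ge\min\{0,\inf_{\partial B}f\}-C\|F\|_{L^\infty},
\end{equation}
where $C$ depends only on the dimension and the ellipticity bounds.

Recall also two facts about subharmonic functions on a Riemannian manifold. A continuous function is subharmonic in distributions if and only if it satisfies the comparison principle with harmonic functions. A nonnegative function which is subharmonic in distributions belongs to $L^\infty_{\rm loc}\cap W^{1,2}_{\rm loc}$. The first fact gives the usual passage from viscosity to distributional inequalities.

\begin{lemma}\label{lem:viscosity}
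Let $u$ and $F$ be continuous functions on a Riemannian manifold. Suppose that $-\Delta\varphi(x)\le F(x)$ whenever $\varphi$ is smooth near $x$, $\varphi\ge u$ near $x$, and $\varphi(x)=u(x)$. Then $-\Delta u\le F$ in distributions.
\end{lemma}

\begin{proof}
On a small ball, choose smooth functions $\widetilde F>F$ and $P$ with $-\Delta P=\widetilde F$. If $H$ is harmonic, then $u-P-H$ has no local maximum, since otherwise $\varphi=P+H+\text{const}$ would violate the hypothesis. Hence $u-P$ is subharmonic, that is, $-\Delta u\le\widetilde F$. Now let $\widetilde F\to F$ uniformly.
\end{proof}

\subsection{Almost geodesic defining functions}
A geodesic defining function for $g_0$ would lose a derivative. An approximate one is enough for us. The construction is of the kind used in \cite{AC,CDLS}.

\begin{lemma}\label{lem:defining}
In the setting of Definition \ref{def:infinity}, let $\hat h$ be a smooth metric conformal to $h$ near $x_0\in M$. Near $x_0$ there is a $C^3$ defining function $r$ such that $\bar g=r^2g_0$ is $C^2$ up to $M$, induces $\hat h$, and satisfies
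\begin{equation}\label{eq:defining}
|d\log r|^2_{g_0}=1+o(r^2),\qquad
-\Delta_{g_0}\log r=n+\frac{R_{\hat h}}{2(n-1)}r^2+o(r^2).
\end{equation}
Here $R_{\hat h}$ is extended continuously off $M$.
\end{lemma}

\begin{proof}
For any $C^3$ defining function $r$ with $\bar g=r^2g_0\in C^2$, we have
\[
Ric_{g_0}+ng_0=Ric_{\bar g}+(n-1)\frac{\bar\nabla^2r}{r}+\Big(\frac{\bar\Delta r}{r}-\frac{nQ}{r^2}\Big)\bar g,
\qquad Q=|dr|^2_{\bar g}-1 .
\]
By \eqref{eq:decay}, the $\bar g$-norm of this tensor tends to zero at $M$. In particular, the $C^2$ function $Q=|d\log r|_{g_0}^2-1$ vanishes on $M$.

Work in coordinates $(x,\tau)$ near $x_0$. For $k\in\{0,1,2\}$ and $b\in C^{2-k}_c(\R^n)$, set $\tilde b(x,\tau)=\int b(x-\tau\xi)\eta(\xi)\,d\xi$, where $\eta$ is a standard mollifier. Then $\tilde b$ is $C^{2-k}$ up to the boundary, and $\tau^j\nabla^{2-k+j}\tilde b\to0$ for $j\ge1$. The Leibniz rule gives $r^k\tilde b\in C^2$ and $r^{k+1}\tilde b\in C^3$ for every $C^3$ defining function $r$. Also $|d\tilde b|_{g_0}=o(1)$.

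Start with $r=\tau\tilde b$, where $b\in C^2$ is chosen so that $r^2g_0$ induces $\hat h$ near $x_0$. Then, for $k=1$ and $k=2$ in turn, write $Q=br^k+o(r^k)$ with a new function $b\in C^{2-k}$, and replace $r$ by $r(1-\frac1{2k}\tilde br^k)$. This preserves the regularity and the induced metric. It multiplies $|d\log r|^2_{g_0}$ by $1-br^k+o(r^k)$, so the new $Q$ is $o(r^k)$. After both steps $Q=o(r^2)$, which is the first assertion in \eqref{eq:defining}.

The formula for the Ricci tensor now reads
\begin{equation}\label{eq:hessian}
(n-1)\bar\nabla^2r+(\bar\Delta r)\bar g=-r\,Ric_{\bar g}+o(r).
\end{equation}
Its trace gives $2n\bar\Delta r=-rR_{\bar g}+o(r)$. Hence $\bar\nabla^2r=O(r)$, and $M$ is totally geodesic. Since $Q\in C^2$ and $Q=o(r^2)$, we have $2\bar\nabla^2r(\bar\nabla r,\cdot)=dQ=o(r)$. Evaluating \eqref{eq:hessian} on $\nu=\bar\nabla r$ therefore gives $\bar\Delta r=-r\,Ric_{\bar g}(\nu,\nu)+o(r)$. Thus $R_{\bar g}=2n\,Ric_{\bar g}(\nu,\nu)$ on $M$, and the Gauss equation yields
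\[
R_{\hat h}=R_{\bar g}-2Ric_{\bar g}(\nu,\nu)=2(n-1)Ric_{\bar g}(\nu,\nu).
\]
The second assertion follows from $-\Delta_{g_0}\log r=n|dr|^2_{\bar g}-r\bar\Delta r$.
\end{proof}

The flow of $\bar\nabla r/|\bar\nabla r|^2$ provides $C^2$ coordinates $(x,r)$ near $x_0$. By \eqref{eq:decay} and \eqref{eq:defining}, in these coordinates
\begin{equation}\label{eq:speed}
|d\log r|_{g_+}=1+o(r^2),\qquad |r\partial_r|_{g_+}=1+o(r^2).
\end{equation}
Moreover, $r^2g_+$ extends continuously to $M$, where it equals $dr^2+\hat h$.

\section{Liouville-type theorems for subsolutions}

In this section we prove the analytic statements. None of them involves the manifold $X$.

\subsection{Degenerate equations on the half-space}
Write $\Delta_aW=\dv(y^a\nabla W)$. The following is a Phragm\'en--Lindel\"of principle of a familiar type; compare \cite[Section 3]{L} and, for solutions, \cite{WZ}.

\begin{lemma}\label{lem:PL}
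Let $0\le a<1$ and $W\in C^2(\pR)\cap C(\overline{\pR})$. If $\Delta_aW\ge0$, $W\le1$, and $W=0$ on $\R^n$, then $W\le0$.
\end{lemma}

\begin{proof}
The function $\Psi_\ell=\ell^{-2}(|x|^2-ny^2)+(n+1)(y/\ell)^{1-a}$ satisfies $\Delta_a\Psi_\ell=-2na\ell^{-2}y^a\le0$. On the cylinder $\{|x|\le\ell,\ 0\le y\le\ell\}$ it is at least $|x|^2/\ell^2+(y/\ell)^{1-a}$, so it dominates $W$ on the boundary of the cylinder. By the maximum principle $W\le\Psi_\ell$ inside. Let $\ell\to\infty$.
\end{proof}

\subsection{Subharmonic functions with a singular set}
The next lemma combines the cut-off functions of Harvey and Polking \cite{HP} with Yau's $L^q$ Liouville theorem \cite{Y}.

\begin{lemma}\label{lem:removable}
Let $(\widehat M^n,h)$, $n\ge3$, be complete and connected, and let $\Lambda$ be closed with locally finite $\cH^{d_n}$-measure. If $w\ge0$ is subharmonic on $\widehat M\setminus\Lambda$ and $w\in L^q$, then $w$ is constant.
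\end{lemma}

\begin{proof}
Let $q'=\frac{2n}{n+2}$ be the exponent dual to $q$, and note that $n-2q'=d_n$. Fix a smooth function $\eta\ge0$ with compact support in a coordinate chart. Given $\epsilon>0$, cover $\Lambda\cap\operatorname{supp}\eta$ by finitely many distinct closed dyadic cubes $Q_j$ with sides $\ell_j\le\epsilon$ and $\sum\ell_j^{d_n}\le C$. Here and below $C$ is independent of $\epsilon$. Choose $0\le\chi_j\le1$, equal to $1$ near $Q_j$ and supported in the doubled cube $2Q_j$, with $|\nabla^k\chi_j|\le C\ell_j^{-k}$ for $k=1,2$. Put $\theta=\prod_j(1-\chi_j)$ and $E=\bigcup_j2Q_j$.

A point lies in at most $3^n$ doubled cubes of each size. Summing a geometric series, we find that $|\nabla\theta|+|\nabla^2\theta|\le C\ell(x)^{-2}$ at $x\in E$, where $\ell(x)$ is the least $\ell_j$ with $x\in2Q_j$. Hence
\[
\int(|\nabla\theta|+|\nabla^2\theta|)^{q'}\le C\sum_j\ell_j^{n-2q'}\le C,
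\qquad |E|\le C\epsilon^{n-d_n}.
\]
The function $\theta\eta$ is nonnegative and has compact support in $\widehat M\setminus\Lambda$. By H\"older's inequality,
\[
0\le\int w\,\Delta(\theta\eta)\le\int w\,\Delta\eta+C\|w\|_{L^q(E)}.
\]
Letting $\epsilon\to0$, we conclude that $w$ is subharmonic on $\widehat M$.

In particular $w\in L^\infty_{\rm loc}\cap W^{1,2}_{\rm loc}$. By completeness there are compactly supported cut-offs $0\le\eta_\ell\le1$, equal to $1$ on the ball of radius $\ell$ about a fixed point, with $|\nabla\eta_\ell|\le C/\ell$. Testing with $\eta_\ell^2w^{q-1}$ gives
\[
\int\eta_\ell^2w^{q-2}|\nabla w|^2\le C\int w^q|\nabla\eta_\ell|^2\longrightarrow0 .
\]
Thus $w$ is constant.
\end{proof}

\subsection{Lower bounds for the volume}
We now show that a conformal metric with scalar curvature at most $n(n-1)$ cannot have small volume.

\begin{proposition}\label{prop:lower}
Let $(\widehat M,h)$ and $\Lambda$ be as in Theorem \ref{main:volume}. Let $u\in L^q$ be positive and continuous on $\widehat M\setminus\Lambda$, and suppose that $L_hu\le n(n-1)u^{q-1}$ there in distributions. Then
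\[
\int u^q\,dV_h\ge|S^n|\Big(\frac{Y(\widehat M)}{Y(S^n)}\Big)^{n/2}.
\]
\end{proposition}

\begin{proof}
Write $Y=Y(\widehat M)$. The completion of $C_c^\infty(\widehat M)$ in the norm $(\int\varphi L_h\varphi)^{1/2}$ is a Hilbert space which maps into $L^q$ with norm at most $Y^{-1/2}$. Since $u^{q-1}\in L^{q'}$, the Riesz representation theorem gives $v\in L^q$ with
\[
L_hv=n(n-1)u^{q-1}\ \text{ on }\widehat M,\qquad Y\|v\|_{L^q}\le n(n-1)\|u\|_{L^q}^{q-1}.
\]
By elliptic regularity, $v$ is continuous off $\Lambda$, and there $L_h(u-v)\le0$. As $R_h\ge0$, the function $u-v$ is subharmonic on the open set where it is positive. Hence $w=\max(u-v,0)$ is subharmonic on $\widehat M\setminus\Lambda$, and it is constant by Lemma \ref{lem:removable}.

Suppose that this constant is positive. Then $L_h(u-v)\le0$ forces $R_h\equiv0$, and $w\in L^q$ forces $\widehat M$ to have finite volume. The cut-offs $\eta_\ell$ then show that $Y=0$, a contradiction.

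Therefore $0<u\le v$, and $Y\le n(n-1)\|u\|_{L^q}^{q-2}$. Since $\frac{q-2}q=\frac2n$, this is the claim.
\end{proof}

In dimension two we use Bol's inequality \cite{B}: if a smooth metric on a closed disc has Gauss curvature at most $K_0>0$, area $A$ and boundary length $L$, then $L^2\ge A(4\pi-K_0A)$. The following consequence is well known for smooth $w$.

\begin{proposition}\label{prop:lower2}
If $w$ is continuous on $\R^2$ and $-\Delta w\le e^{2w}$ in distributions, then $\int_{\R^2}e^{2w}\ge4\pi$.
\end{proposition}

\begin{proof}
We may assume that the integral is finite. Let $A(\ell)$ and $L(\ell)$ be the area and perimeter of $\{|x|\le\ell\}$ for $e^{2w}|dx|^2$. On this disc the mollifications of $w$ satisfy $-\Delta w_\epsilon\le(1+o(1))e^{2w_\epsilon}$. Applying Bol's inequality and letting $\epsilon\to0$, we get $L^2\ge A(4\pi-A)$. The Cauchy--Schwarz inequality gives $L^2\le2\pi\ell A'$, so $\int_1^\infty L^2\,d\ell/\ell<\infty$. Hence $L(\ell_j)\to0$ for some $\ell_j\to\infty$, and $\lim A\ge4\pi$.
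\end{proof}

\section{The metric induced at infinity by a distance function}

Throughout this section, $(X,g_+)$ is complete and connected, $Ric_{g_+}\ge-ng_+$, and $(M,[h])$ lies at infinity. We fix $p\in X$ and set $t=d(p,\cdot)$. Geodesics have unit speed for $g_+$.

\subsection{Boundary values of the distance function}

\begin{proposition}\label{prop:continuity}
The function $\tau e^t$ extends to a positive continuous function on $\oN$. Every $x\in M$ is the limit in $\oN$ of a geodesic ray from $p$.
\end{proposition}

\begin{proof}
Take $r$ from Lemma \ref{lem:defining} near $x$, with $\hat h=h$. In this proof we set
\[
y=\frac r{1+r},\qquad \bar g=y^2g_+,\qquad \Phi=t+\log y,
\]
and we let $\bar d$ be the distance of the continuous metric $\bar g$. By \eqref{eq:speed}, on a small compact neighborhood $K$ of $x$ in $\oN$, with $p\notin K$, we have
\[
|d\log y|_{g_+}\le1,\qquad |y\partial_y|_{g_+}\le1+Cy.
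\]
It suffices to show that $\Phi(z)$ has a finite limit as $z\to x$ in $N$.

Since $t$ is $1$-Lipschitz, $\Phi(x',y)+Cy$ is nondecreasing in $y$ for each $x'$ near $x$. Thus $\phi=\lim_{y\to0}\Phi(x,y)$ exists in $[-\infty,\infty)$. Also $\limsup_{z\to x}\Phi(z)\le\Phi(x,y_0)+Cy_0$ for each small $y_0$, so $\limsup_{z\to x}\Phi(z)\le\phi$. Let $m=\liminf_{z\to x}\Phi(z)$. We must prove that $m$ is finite and equal to $\phi$.

Choose $z_i\to x$ with $\Phi(z_i)\to m$, and minimizing geodesics $\sigma_i:[0,t_i]\to X$ from $p$ to $z_i$. Fix $\delta>0$ so that the closed $\bar d$-ball of radius $2\delta$ about $x$ lies in the interior of $K$. Follow $\sigma_i$ backwards from $z_i$. While it is in $K$, the function $\log y$ changes at rate at most one, so it stays in a compact subset of $N$. Since it ends at $p\notin K$, for large $i$ there is a terminal arc $\sigma_i|_{[\ell_i,t_i]}$ in $K$ of $\bar g$-length $\delta$.

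On this arc $\Phi$ is nondecreasing, so $y(\sigma_i(\ell))\le e^{\Phi(z_i)-\ell}$. The $\bar g$-speed of $\sigma_i$ is $y$. Integrating, we obtain for $\ell_i\le\ell\le t_i$
\begin{equation}\label{eq:tail}
\Phi(\sigma_i(\ell))\le\Phi(z_i),\qquad
\operatorname{length}_{\bar g}\big(\sigma_i|_{[\ell,t_i]}\big)\le e^{\Phi(z_i)-\ell}.
\end{equation}
At $\ell=\ell_i$ this gives $0\le\ell_i\le\Phi(z_i)-\log\delta$. Hence $m$ is finite, the $\ell_i$ are bounded, and $t_i\to\infty$.

A subsequence of the $\sigma_i$ converges in $X$ to a ray $\sigma$ from $p$. Fix a large $\ell$. By \eqref{eq:tail}, for large $i$ the point $\sigma_i(\ell)$ lies in a compact neighborhood of $x$ on which $\Phi\ge m-1$. Then $y(\sigma_i(\ell))\ge e^{m-1-\ell}$, so these points stay in a compact subset of $N$. Passing to the limit in \eqref{eq:tail} gives
\[
\Phi(\sigma(\ell))\le m,\qquad \bar d(\sigma(\ell),x)\le e^{m-\ell}.
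\]
Thus $\sigma(\ell)\to x$, and $\Phi(\sigma(\ell))\to m$ by the definition of $m$.

Write $\sigma(\ell)=(x_\ell,y_\ell)$. We have just shown that $y_\ell=(1+o(1))e^{m-\ell}$. Since $\bar g$ is continuous and equals $dy^2+h$ at $x$,
\[
d_h(x_\ell,x)^2+y_\ell^2=(1+o(1))\,\bar d(\sigma(\ell),x)^2\le(1+o(1))\,y_\ell^2 .
\]
Therefore $d_h(x_\ell,x)=o(y_\ell)$, and the $g_+$-distance from $\sigma(\ell)$ to $(x,y_\ell)$ tends to zero. It follows that $\phi=\lim\Phi(x,y_\ell)=m$.
\end{proof}

Consequently, $4e^{-2t}g_+$ extends to a continuous metric on $\oN$. We denote by $h_p$ the metric it induces on $M$. It is a positive continuous multiple of $h$.

\begin{proposition}\label{prop:upper}
We have $\Vol(M,h_p)\le|S^n|\,\Theta(p)$.
\end{proposition}

\begin{proof}
Let $h_0$ be the metric induced by $\tau^2g_+$. Then $h_p=\psi^2h_0$, where $\psi$ is the boundary value of $2e^{-t}/\tau$. Fix a compact set $K\subset M$ and $\epsilon>0$, and take a collar $K\times[0,\delta)$ whose second coordinate is $\tau$. Recall that $|d\tau|_{\tau^2g_+}=1$ on $M$. If $\delta$ is small, then on the collar
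\[
dV_{g_+}\ge(1-\epsilon)\tau^{-n-1}d\tau\,dV_{h_0},\qquad t\le\log\frac2{\tau\psi}+\epsilon .
\]
So $B(p,\ell)$ contains the part of the collar where $\tau>2e^{\epsilon-\ell}/\psi$, and
\[
\Vol B(p,\ell)\ge\frac{1-\epsilon}n\int_K\big(2^{-n}e^{n(\ell-\epsilon)}\psi^n-\delta^{-n}\big)dV_{h_0}.
\]
Divide by $V(\ell)\sim|S^n|e^{n\ell}/(n2^n)$ and let $\ell\to\infty$. Then let $\epsilon\to0$ and let $K$ exhaust $M$.
\end{proof}

\subsection{The scalar curvature bound}
The next proposition is the key step. It says that $h_p$ has scalar curvature at most $n(n-1)$ in the viscosity sense.

\begin{proposition}\label{prop:scalar}
Let $\hat h$ be a smooth metric conformal to $h$ near $x_0\in M$. If $\hat h\ge h_p$ near $x_0$, with equality at $x_0$, then $R_{\hat h}(x_0)\le n(n-1)$.
\end{proposition}

\begin{proof}
Let $r$ be given by Lemma \ref{lem:defining} for $\hat h$. Put $T=\log(2/r)$ and $v=t-T$. By Proposition \ref{prop:continuity}, $v$ is continuous up to $M$, and $h_p=e^{-2v}\hat h$. Thus $v\ge0$ on $M$ near $x_0$, and $v(x_0)=0$.

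We first bound $v$ on both sides. By \eqref{eq:speed}, $\partial_rv=\partial_rt+1/r\ge-o(r)$ almost everywhere on each vertical line. Integrating from the boundary gives
\begin{equation}\label{eq:below}
v\ge-o(r^2)\quad\text{near }x_0.
\end{equation}
Next let $\sigma$ be a ray from $p$ converging to $x_0$. Along it $v\to0$, so $r(\sigma(\ell))\sim2e^{-\ell}$. By \eqref{eq:speed} again,
\[
\frac d{d\ell}v(\sigma(\ell))\ge1-|dT|_{g_+}\ge-o(e^{-2\ell}).
\]
Set $z_i=\sigma(i)$ and $r_i=r(z_i)$. Integrating from $i$ to $\infty$, we find
\begin{equation}\label{eq:above}
v(z_i)\le o(r_i^2).
\end{equation}

Suppose now that $J=R_{\hat h}(x_0)/(2(n-1))$ is greater than $n/2$. In smooth coordinates $(x,\tau)$, pull everything back to the unit ball $B\subset\R^{n+1}$ by the map $\zeta\mapsto z_i+\frac12\tau(z_i)\zeta$. On $B$, uniformly in $i$, the metric $g_0$ is comparable to the Euclidean metric and bounded in $C^1$, the ratio $r/r_i$ is bounded above and away from zero, and $\nabla T$ is bounded. Define the matrix fields
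\[
A_i=\sqrt{\det g_+}\;g_+^{-1},\qquad A_i^0=\sqrt{\det g_0}\;g_0^{-1}.
\]
By \eqref{eq:decay}, both $A_i-A_i^0$ and $\sqrt{\det g_+}-\sqrt{\det g_0}$ are $o(r_i^2)$.

We have $e^{-t}=\frac12re^{-v}$, and $v\to0$ uniformly on these balls. Hence $n\coth t=n+\frac n2r^2+o(r_i^2)$. The inequality \eqref{eq:laplace} and the identity \eqref{eq:defining} become
\begin{align*}
\dv(A_i\nabla t)&\le\sqrt{\det g_0}\,\big(n+\tfrac n2r^2+o(r_i^2)\big),\\
\dv(A_i^0\nabla T)&=\sqrt{\det g_0}\,\big(n+Jr^2+o(r_i^2)\big).
\end{align*}
Since $J>n/2$, there is $c_1>0$ such that, for large $i$,
\[
\dv(A_i\nabla t)-\dv(A_i^0\nabla T)\le-c_1r_i^2 .
\]
Let $b=\kappa(1-|\zeta|^2)$, with $\kappa>0$ so small that $|\dv(A_i^0\nabla b)|\le c_1$ for all $i$. The Lipschitz function $f_i=r_i^{-2}v-b$ then satisfies, weakly,
\[
\dv(A_i\nabla f_i)\le\dv F_i,\qquad F_i=(A_i^0-A_i)(r_i^{-2}\nabla T+\nabla b).
\]
Here $F_i\to0$ uniformly. By \eqref{eq:below}, $f_i\ge-o(1)$ on $\partial B$, so \eqref{eq:GT} gives $f_i(0)\ge-o(1)$. On the other hand, \eqref{eq:above} gives $f_i(0)\le o(1)-\kappa$. This is a contradiction.
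\end{proof}

\begin{corollary}\label{cor:subsolution}
If $n\ge3$ and $h_p=u^{4/(n-2)}h$, then $L_hu\le n(n-1)u^{q-1}$ in distributions. If $M=\R^2$ and $h_p=e^{2w}|dx|^2$, then $-\Delta w\le e^{2w}$ in distributions.
\end{corollary}

\begin{proof}
Let $\varphi$ be a smooth function touching $u$, or $w$, from above. Apply Proposition \ref{prop:scalar} to $\varphi^{4/(n-2)}h$, or to $e^{2\varphi}|dx|^2$. These metrics have scalar curvatures $\varphi^{1-q}L_h\varphi$ and $-2e^{-2\varphi}\Delta\varphi$, respectively. Lemma \ref{lem:viscosity} finishes the proof.
\end{proof}

\section{Liouville-type theorems on complete manifolds}

In this section we prove the results stated in the introduction.

\subsection{Volume comparison and rigidity}

\begin{proof}[Proof of Theorem \ref{main:volume}]
Write $h_p=u^{4/(n-2)}h$ on $\widehat M\setminus\Lambda$. By Proposition \ref{prop:upper}, $\int u^q\,dV_h\le|S^n|\Theta(p)$, so $u\in L^q$. Corollary \ref{cor:subsolution} and Proposition \ref{prop:lower} then give $\Theta(p)\ge(Y(\widehat M)/Y(S^n))^{n/2}$. The volume ratio at any radius is at least $\Theta(p)$.
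\end{proof}

Once $X$ is known to be hyperbolic, we must compare $M$ with the usual sphere at infinity. Let $\B$ be the ball model of $\Hy^{n+1}$.

\begin{lemma}\label{lem:embedding}
Suppose that $(M,[h])$ lies at infinity of $X=\B$, and let $p$ be the center. Then the inclusion $N\subset\B$ extends to a homeomorphism $\iota$ of $\oN$ onto a relatively open subset of $\overline\B$. It maps $M$ into $S^n$, and $\iota:(M,h_p)\to S^n$ is $1$-quasiconformal and preserves lengths.
\end{lemma}

\begin{proof}
The Euclidean metric of $\B$ is $(1+\cosh t)^{-2}g_+$. By Proposition \ref{prop:continuity}, its restriction to $N$ extends to a continuous metric on $\oN$ inducing $h_p$. Let $\tilde d$ be the distance of this metric. The inclusion is $1$-Lipschitz for $\tilde d$, so it has a continuous extension $\iota$. Since $t\to\infty$ at $M$, we have $\iota(M)\subset S^n$.

Fix $x\in M$, and take $\delta$ so small that the closed $\tilde d$-ball of radius $4\delta$ about $x$ is compact. Let $z\in N$ and $z'\in\B$ satisfy $\tilde d(z,x)<\delta$ and $|z-z'|<2\delta$. Follow the straight segment from $z$ to $z'$, on which $t$ is bounded. As long as it is in $N$, it stays within $\tilde d$-distance $3\delta$ of $x$, hence in a compact subset of $N$. So the whole segment lies in $N$, and $\tilde d(z,z')=|z-z'|$.

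Letting $z\to x$, we see that the part of the $\tilde d$-ball of radius $\delta$ about $x$ which lies in $N$ is exactly $\B\cap\{|z'-\iota(x)|<\delta\}$, and that the two distances agree on it. By continuity and compactness, $\iota$ maps this $\tilde d$-ball isometrically onto a neighborhood of $\iota(x)$ in $\overline\B$. Distinct points of $M$ have disjoint such balls, so they have distinct images. Finally, for $x',x''\in M$ tending to $x$,
\[
|\iota(x')-\iota(x'')|=\tilde d(x',x'')=(1+o(1))\,d_{h_p}(x',x''),
\]
which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:rigidity}]
If $n\ge3$, Theorem \ref{main:volume} with $\widehat M=S^n$ gives $\Theta(p)=1$. If $n=2$, then $S^2\setminus\Lambda$ is conformal to $\R^2$. Proposition \ref{prop:upper}, Corollary \ref{cor:subsolution} and Proposition \ref{prop:lower2} give $4\pi\le\Vol(\R^2,h_p)\le4\pi\Theta(p)$. In both cases $X$ is isometric to $\B$.

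The set $S^n\setminus\Lambda$ is connected, because $\cH^{n-1}(\Lambda)=0$. By Lemma \ref{lem:embedding}, $\iota$ is a $1$-quasiconformal embedding of it into $S^n$. For $n\ge3$, such a map is the restriction of a M\"obius transformation, by Gehring's form of Liouville's theorem \cite{Ge}. For $n=2$, it is a holomorphic or antiholomorphic injection of the plane into the Riemann sphere, so it is again M\"obius. After composing with an isometry of $\B$, we may assume that $\iota$ is the identity on $S^n\setminus\Lambda$.
\end{proof}

\subsection{Liouville-type theorem for compactified metrics}

\begin{proof}[Proof of Theorem \ref{main:liouville}]
By Theorem \ref{main:rigidity} and Lemma \ref{lem:embedding}, we may take $X=\pR$ and $g_+=y^{-2}|dz|^2$, with $\oN$ a neighborhood of $\R^n$ in $\overline{\pR}$. Both $y^2g_+$ and $\rho^2g_+$ extend continuously to $\oN$ and induce $|dx|^2$. Hence $\rho/y$ extends continuously to $\overline{\pR}$, with value $1$ on $\R^n$.

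Put $f=\log\rho$ and $F=1-|df|^2_{g_+}=1-|\nabla^*\rho|^2$. By (2), $y\partial_yf\le1$. So $\rho/y$ is nonincreasing in $y$, and $\rho\le y$.

The transformation law of the scalar curvature is
\begin{equation}\label{eq:scalar}
\rho^2R^*=-2n(\Delta_+f+n)+n(n-1)F .
\end{equation}
If $g^*$ is adapted, \eqref{eq:adapted} says that $\Delta_+f+n=(n-s)F$. Then $\rho^2R^*=-n(1-2\gamma)F$, and (3) holds with $c=n(1-2\gamma)<n$. It therefore suffices to consider (3). As $F\ge0$, we may assume that $0\le c<n$.

Set $a=c/n$ and $\beta=(n-1+a)/2>0$. By \eqref{eq:scalar}, condition (3) is the inequality $\Delta_+f+n\le\beta F$, that is, $\Delta_+\rho^\beta+\beta(n-\beta)\rho^\beta\le0$. Writing $\rho^\beta=y^\beta U$, we compute
\[
\Delta_+\rho^\beta+\beta(n-\beta)\rho^\beta=y^{\beta+2-a}\Delta_aU .
\]
Thus (3) is equivalent to
\begin{equation}\label{eq:super}
\Delta_a(\rho/y)^\beta\le0 .
\end{equation}
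Lemma \ref{lem:PL}, applied to $W=1-(\rho/y)^\beta$, gives $\rho\ge y$. Hence $\rho\equiv y$.
\end{proof}

\begin{remark}
For an adapted compactification of an Einstein metric with $\gamma\ne\frac12$, the identity $\rho^2R^*=n(2\gamma-1)F$ shows that (2) is equivalent to the sign condition $(2\gamma-1)R^*\ge0$. For $\gamma=\frac12$ we have $R^*\equiv0$, and (2) has to be assumed separately.
\end{remark}

\subsection{Einstein fillings of Kleinian manifolds}

\begin{proof}[Proof of Corollary \ref{main:kleinian}]
The limit set of a convex cocompact group has finite Hausdorff measure in its dimension \cite{Su}. Hence $\cH^{d_n}(\Lambda)<\infty$ and $\cH^{n-2}(\Lambda)=0$. It follows that $\Omega=S^n\setminus\Lambda$ is connected and simply connected: after stereographic projection, almost every translate of a Lipschitz arc or disc misses $\Lambda$.

Let $\oN$ be the universal cover of $\overline X$, with the lifted metric on its interior $N$. By the injectivity assumption, each component of $\partial\oN$ is a conformal copy of $\Omega$, on which its stabilizer acts as $\Gamma$. Apply Theorem \ref{main:rigidity} to one component. It identifies $N$ with $\B$, and that component with $\Omega\subset S^n$.

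Now apply Lemma \ref{lem:embedding} to all of $\partial\oN$. Distinct components have disjoint open images in $S^n$. Since $\Omega$ is dense, there is only one component. So the deck group stabilizes $\Omega$ and acts on it as $\Gamma$. An isometry of $\B$ is determined by its action on $\Omega$. Hence the deck group is $\Gamma$, and $X=\B/\Gamma$.
\end{proof}

\section{Examples}

In this section we examine how far the hypotheses can be relaxed.

\subsection{The rate of decay}
Let $\chi\in C_c^\infty((0,\infty))$ be nonzero with $0\le\chi\le1$. Solve $f''=(1-\chi)f$ with $f(0)=0$ and $f'(0)=1$, and consider the smooth complete metric $g_+=dt^2+f(t)^2h_{S^n}$ on $\R^{n+1}$. We have $f''\le f$, and $1+f^2-f'^2\ge0$ because its derivative is $2\chi ff'$. So the sectional curvatures are at least $-1$, and they are not all equal to $-1$.

For large $t$ we have $f=Ae^t+Be^{-t}$ with $A>0$. In terms of $\tau=e^{-t}/A$,
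\[
g_+=\tau^{-2}\big(d\tau^2+(1+AB\tau^2)^2h_{S^n}\big).
\]
The hyperbolic metric has the same form with $AB=-\frac14$. Thus Theorem \ref{main:rigidity} fails if $o(\tau^2)$ is replaced by $O(\tau^2)$ in \eqref{eq:decay}.

\subsection{The size of the singular set}
For $n=2$, the quotient of $\Hy^3$ by a parabolic translation has a flat cylinder at infinity. This cylinder is conformal to $S^2$ minus two points, so Theorem \ref{main:rigidity} fails for two points.

For any $n\ge2$, we use the Janus metrics, which originate in \cite{BGH}. Let $\mu>0$ be small, and let $f_0$ be the largest root of $P(f)=f^2-1+\mu f^{2-2n}$, which is simple. Solve $f''=\frac12P'(f)$ with $f(0)=f_0$ and $f'(0)=0$. Then $f$ is even, $f\ge f_0>0$, and $f'^2=P(f)$. The complete metric $g_+=dt^2+f(t)^2g_{\Hy^n}$ on $\R\times\Hy^n$ satisfies
\[
Ric_{g_+}+ng_+=n(n-1)\mu f^{-2n}dt^2\ge0,
\]
and it is not hyperbolic. For large $t$ we have $(\operatorname{arccosh}f)'=1+O(f^{-2n})$, so $f=\cosh(|t|-t_0)(1+O(e^{-2n|t|}))$ for a constant $t_0$. Since $dt^2+\cosh^2t\,g_{\Hy^n}$ is the metric of $\Hy^{n+1}$, the complement of an equator in $S^n$ lies at infinity. The critical dimension of $\Lambda$ is therefore between $d_n$ and $n-1$.

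\subsection{The scalar curvature condition}
On $(\pR,y^{-2}|dz|^2)$, define
\[
G(x,y)=\int_{\R^n}\big(y^2+|x-\xi|^2\big)^{-n/2}e^{-|\xi|^2}d\xi .
\]
The function $y^{n/2}G$ is a positive superposition of images of $y^{n/2}$ under hyperbolic isometries. Hence $\Delta_1G=0$ and $|d\log(y^{n/2}G)|_{g_+}\le\frac n2$. Moreover, $G\to\infty$ locally uniformly as $y\to0$, and $G\to0$ as $y\to\infty$.

Choose a smooth, concave, nondecreasing function $\chi$ on $[0,\infty)$ with $\chi(\lambda)=\lambda$ for $\lambda\le\frac12$ and $\chi(\lambda)=1$ for $\lambda\ge2$. Put $\rho=y\,\chi(G)^{2/n}$. Then $\rho=y$ near $\R^n$, but $\rho\not\equiv y$. With $\theta=G\chi'(G)/\chi(G)\in[0,1]$,
\[
d\log\rho=(1-\theta)\,d\log y+\theta\cdot\tfrac2n\,d\log(y^{n/2}G),
\]
so $|\nabla^*\rho|\le1$. Finally, $\Delta_1\chi(G)=y\chi''(G)|\nabla G|^2\le0$. This is \eqref{eq:super} with $a=1$ and $\beta=\frac n2$, which is condition (3) of Theorem \ref{main:liouville} with $c=n$. So the restriction $c<n$ is sharp.

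\end{document}
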